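\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tors}{tors}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\tqed}{\hfill$\triangleleft$}

\title{How Large Can the Order of a Stable Homotopy Class Be?}
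\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Burklund proved that the $p$-torsion exponent of the $n$-th stable stem is $o(n)$.
We prove that it is at most $\frac16\log_p(n)^3+O(\log(n)^2)$.
The image of $J$ reaches $\log_p(n)-O(1)$, so the bound is optimal up to the power of the logarithm.
The main step applies to every connective spectrum: a class in degree $n$ of Adams--Novikov filtration greater than $\log_p(n+3)$ is annihilated by $p^{O(\log(n)^3)}$.
It is proved with a transfer along Ravenel's spectra $X(k)$ and does not use the nilpotence theorem.

In an appendix we deduce a polylogarithmic bound on the torsion exponent of $\pi_{k+n}S^k$ which is uniform in $k$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For $n>0$ the group $\pi_n\Ss$ is finite, and one of the simplest things to ask about it is the largest order of an element.
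For an abelian group $G$, let $\tors_p(G)$ be the least $e$ such that $p^e$ annihilates the torsion subgroup of $G_{(p)}$.
This paper is about the growth of $\tors_p(\pi_n\Ss)$.

\subsection{Torsion bounds}\

The classical bounds are linear in $n$.
Vanishing lines in the Adams spectral sequence, due to Adams \cite{AdSHT} and Liulevicius \cite{Liu}, give
\[ \tors_p(\pi_n\Ss)\le \frac{n}{2p-2}+O(1). \]
The slope was lowered by Davis and Mahowald \cite{DM}, by Gonz\'alez \cite{Gon} and by Burklund \cite[Appendix B]{BHS}.
The best bound we know of is the main theorem of \cite{Bur},
\[ \tors_p(\pi_n\Ss)\le C_p\, g(n)+\log_p(n)+2 = o(n), \]
where $g$ is the vanishing curve on the $E_\infty$-page of the Adams--Novikov spectral sequence.
The estimate $g(n)=o(n)$ is a form of the nilpotence theorem \cite{DHS}, and it is used in \cite{Bur} without a rate.
Hopkins and Smith conjecture that $g(n)=n^{1/2+o(1)}$ (see \cite[Section 2]{Bur}), so roughly $\sqrt n$ is the most one expects from this method.
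We prove the following, unconditionally.

\begin{thm}\label{thm:main}
Let $p$ be any prime, let $n\ge1$ and let $m=\lfloor\log_p\frac{n+3}{2}\rfloor$. Then
\[ \tors_p(\pi_n\Ss)\le\binom{m+3}{3}+3m. \]
In particular $\tors_p(\pi_n\Ss)\le\frac16\log_p(n)^3+O(\log(n)^2)$.
\end{thm}

The stable arguments just mentioned show that high filtrations are empty and then count the filtrations which remain.
We instead leave the high filtrations in place and annihilate all of them at once.
This step has nothing to do with the sphere.

\begin{thm}\label{thm:high-intro}
Let $M$ be a connective $p$-local spectrum, let $n\ge0$ and let $m=\lfloor\log_p\frac{n+3}{2}\rfloor$.
Every class in $\pi_nM$ of Adams--Novikov filtration greater than $m$ is annihilated by $p^{\binom{m+3}{3}}$.
\end{thm}

Only logarithmically many filtrations are left, and for these we use Burklund's torsion bound on the $E_2$-page.

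The model for the proof of Theorem \ref{thm:high-intro} is the fact that the order of a finite group annihilates its higher cohomology.
We approach $\MU$ through the spectra $X(k)$, of which only about $\log_p(n)$ matter in degree $n$.
In a range, $X(k+1)$ is approximated by an $X(k)$-module with $p^j$ even cells.
The trace of the identity of this module is $p^j$, and this number plays the part of the order of the group.
These finite modules are the ones used by Devinatz, Hopkins and Smith \cite{DHS}, and the trace is a twisted form of the Euler characteristic formula of Becker and Gottlieb \cite{BG}.
What we add is the use of this trace to move classes from the $X(k+1)$-Adams filtration to the $X(k)$-Adams filtration while losing only one filtration.

\begin{rmk}
Some hypothesis on the filtration is needed in Theorem \ref{thm:high-intro}.
The attaching map in $\pi_{2d-1}\Sigma^\infty\C P^{d-1}$ of the top cell of $\C P^d$ has positive Adams--Novikov filtration and order $d!$ \cite{Mos}.
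Likewise, Theorem \ref{thm:main} has no analog for Postnikov sections: Mathew \cite{Mat} showed that the $p$-exponent of the identity of $\tau_{[1,n]}\Ss$ is $\frac{n}{2p-2}+O(1)$. \tqed
\end{rmk}

\subsection{Known lower bounds}\

The image of $J$ \cite{AdJ} shows that
\[ \max_{i\le n}\tors_p(\pi_i\Ss)\ge\log_p(n)-O(1). \]
The maximal exponent therefore lies between $\log(n)$ and $\log(n)^3$, up to constants.
We have not closed this gap, and the following question remains open.

\begin{qst}
Is $\tors_p(\pi_n\Ss)=O(\log(n))$?
\end{qst}

Our three logarithms arise as follows.
There are $m$ steps in the descent from $\MU$ to $\Ss$, each step uses up to $m$ transfers, and each transfer costs up to $m+1$ powers of $p$.

\subsection{Integral bounds}\

Since Theorem \ref{thm:main} is uniform in $p$, it also controls the integral stems.

\begin{cor}
Every element of $\pi_n\Ss$, for $n\geq 1$, has order at most $\exp(n^{1/3+o(1)})$.
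\end{cor}

\begin{proof}
There is no $p$-torsion unless $n\ge 2p-3$, that is, unless $m\ge1$.
Theorem \ref{thm:main} therefore gives $\log(p)\tors_p(\pi_n\Ss)=O(\log(n)^3)$ uniformly in $p$.
It suffices to show that at most $n^{1/3+o(1)}$ primes $p>n^{1/3}$ contribute.

At an odd prime the Adams--Novikov group $E_2^{s,t}$ vanishes unless $2p-2$ divides $t$ and $t\ge p(p-1)(s-1)$.
The second condition is read off from the algebraic Novikov and May spectral sequences \cite[Chapters 3 and 4]{Rav}: every multiplicative generator except the exterior class $h_{1,0}$ satisfies $t\ge p(p-1)s$.
So if $p>n^{1/3}$ contributes to $\pi_n\Ss$, then $p-1$ divides $n+s$ for some $0\le s\le O(n^{1/3})$.
Each of these integers has $n^{o(1)}$ divisors.
\end{proof}

\subsection{Unstable bounds}\

At odd primes, Cohen, Moore and Neisendorfer \cite{CMN,Nei} determined the exponent of the torsion in $\pi_*S^k$, which is linear in $k$.
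If one fixes the stem $n$ and lets $k$ vary, their theorem gives a bound linear in $n$.
In Appendix \ref{app:unstable} we prove a polylogarithmic one.

\begin{thm}\label{thm:unstable}
Uniformly in $k\ge1$,
\[ \tors_p(\pi_{k+n}S^k)=\begin{cases}O(\log(n)^4)& p\text{ odd},\\ O(\log(n)^5)& p=2.\end{cases} \]
\end{thm}

The idea of deriving unstable growth estimates from stable ones appears, for ranks and sizes, in the appendix by Burklund and Senger to \cite{Bur} and in work of Boyde \cite{Boy}.

\subsection{Conventions}\

From here on everything is localized at $p$, and $v_p$ is the $p$-adic valuation.
Limits and colimits are homotopy limits and colimits, and a local system on a space is a functor out of that space.
A spectrum is $c$-connective if its homotopy vanishes in degrees less than $c$.
We write
\[ m(n)=\left\lfloor\log_p\frac{n+3}{2}\right\rfloor,\qquad\text{so that}\qquad n+3<2p^{m(n)+1}. \]

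\section{$p$-torsion exponents are polylogarithmic}\label{sec:exp}

In this section we deduce Theorems \ref{thm:main} and \ref{thm:high-intro} from a statement about a single map $X(k)\to X(k+1)$, which is proved in Section \ref{sec:transfer}.

\begin{dfn}
For a ring spectrum $E$, let $\varepsilon\colon J_E\to\Ss$ be the fiber of the unit.
The $E$-Adams filtration on the homotopy of a spectrum $M$ is
\[ F^s_E\pi_nM=\operatorname{im}\big(\pi_n(J_E^{\otimes s}\otimes M)\to\pi_nM\big). \]
For $E=\MU$ this is the Adams--Novikov filtration, and $F^s/F^{s+1}$ is a subquotient of
\[ E_2^{s,n+s}(M)=\Ext^{s,n+s}_{\MU_*\MU}(\MU_*,\MU_*M). \]
If $Y$ is an $E$-module, then $Y\to E\otimes Y$ is split injective, so $\varepsilon\otimes Y$ is null. \tqed
\end{dfn}

The precise form of Theorem \ref{thm:high-intro} is the following.

\begin{thm}\label{thm:high}
Let $M$ be connective, let $n\ge0$ and let $m=m(n)$. Then $p^e\cdot F^{m+1}_\MU\pi_nM=0$, where
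\[ e=\sum_{i=1}^m i(m+2-i)=\binom{m+3}{3}-(m+1). \]
\end{thm}

\begin{rec}\label{rec:Xk}
Let $X(k)$ be the Thom spectrum of $\Omega\SU(k)\to\Omega\SU\simeq\mathrm{BU}$.
These form a sequence of connective $\E_2$-rings with $X(1)=\Ss$, with $\pi_0X(k)=\Z_{(p)}$ and with colimit $\MU$.
We need three facts.
\begin{enumerate}
\item The cofiber of $X(k)\to\MU$ is $2k$-connective, because $H_*X(k)=\Z_{(p)}[b_1,\dots,b_{k-1}]\subset H_*\MU$ with $|b_i|=2i$.
\item For $E=X(k+1)$, the map $E_*X(k)\to E_*E$ is the inclusion $E_*[b_1,\dots,b_{k-1}]\subset E_*[b_1,\dots,b_k]$ \cite[Section 1]{DHS}.
\item There are spectra $T(i)$ such that, for $p^i\le k<p^{i+1}$, the spectrum $X(k)$ is a nonempty sum of suspensions of $T(i)$ \cite[Theorem 6.5.1]{Rav}. \tqed
\end{enumerate}
\end{rec}

\begin{prop}\label{prop:key}
Let $k\ge1$, let $N=p^j$ with $j\ge0$, and put $R=X(k)$ and $E=X(k+1)$.
If $M$ is connective and
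\begin{equation}\label{eq:range} n+2<2k\big((p-1)N+1\big), \end{equation}
then $N$ annihilates the map
\[ \pi_n(J_E\otimes J_E\otimes R\otimes M)\longrightarrow\pi_n(J_E\otimes R\otimes M) \]
induced by $\varepsilon$ on the first factor.
\end{prop}

The proposition involves two copies of $J_E$ but uses up only one of them.
This is what keeps the filtrations in the next corollary, and hence the final exponent, small.

\begin{cor}\label{cor:step}
Under the same hypotheses, $N^s\cdot F_E^{s+1}\pi_nM\subseteq F_R^s\pi_nM$ for all $s\ge0$.
\end{cor}

\begin{proof}
For $0\le a\le s$ put $M_a=J_E^{\otimes(s+1-a)}\otimes J_R^{\otimes a}\otimes M$, mapping to $M$ by $\varepsilon$ on every factor.
Let $x\in F_E^{s+1}\pi_nM$.
We show by induction on $a$ that $N^ax$ lifts to $\pi_nM_a$.
The case $a=0$ is the definition, and the case $a=s$ gives the corollary.

Suppose $a<s$ and that $y\in\pi_nM_a$ lifts $N^ax$.
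Write $M_a=J_E\otimes J_E\otimes M'$, where $M'$ is connective because $J_E$ and $J_R$ are.
Let $\bar y$ be the image of $y$ in $\pi_n(J_E\otimes M')$.
By Proposition \ref{prop:key} for $M'$, the class $N\bar y$ maps to zero in $\pi_n(J_E\otimes R\otimes M')$.
It therefore lifts to $\pi_n(J_E\otimes J_R\otimes M')\cong\pi_nM_{a+1}$.
\end{proof}

We need Corollary \ref{cor:step} only when $k+1$ is a power of $p$, since the other steps cost nothing.

\begin{lem}\label{lem:free}
Let $M$ be connective and let $s\ge0$.
\begin{enumerate}
\item If $p^i\le k\le k'<p^{i+1}$, then $F^s_{X(k')}\pi_nM\subseteq F^s_{X(k)}\pi_nM$.
\item If $n<2k-1$, then $F^s_\MU\pi_nM\subseteq F^s_{X(k)}\pi_nM$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $\varepsilon\colon J_{X(k')}\to\Ss$ is null after tensoring with $X(k')$.
By Recollection \ref{rec:Xk}(3) it is then null after tensoring with $T(i)$, and hence after tensoring with $X(k)$.
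Its composite with the unit $\Ss\to X(k)$ is therefore null, so it lifts to a map $J_{X(k')}\to J_{X(k)}$ over $\Ss$.
Now take tensor powers.

(2) The cofiber of $J_{X(k)}\to J_\MU$ is $(2k-1)$-connective.
So is the cofiber of $J_{X(k)}^{\otimes s}\otimes M\to J_\MU^{\otimes s}\otimes M$, and this map is thus onto on $\pi_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
Write $F^s_k$ for $F^s_{X(k)}\pi_nM$.
Since $n<2(p^{m+1}-1)-1$, Lemma \ref{lem:free} gives
\[ F^{m+1}_\MU\pi_nM\subseteq F^{m+1}_{p^{m+1}-1}\subseteq F^{m+1}_{p^m}. \]
For $1\le i\le m$ take $k=p^i-1$ and $N=p^{m+2-i}$.
Then $k\ge p^{i-1}$, so $2kN\ge2p^{m+1}>n+3$ and \eqref{eq:range} holds.
Corollary \ref{cor:step} with $s=i$, followed by Lemma \ref{lem:free}(1), gives
\[ p^{i(m+2-i)}\cdot F^{i+1}_{p^i}\subseteq F^i_{p^i-1}\subseteq F^i_{p^{i-1}}. \]
Applying this for $i=m,m-1,\dots,1$ shows that $p^e\cdot F^{m+1}_\MU\pi_nM\subseteq F^1_1$.
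The last group is zero because $X(1)=\Ss$.
\end{proof}

We turn to the low filtrations.
The following is Burklund's bound on the $E_2$-page \cite[Section 2]{Bur}.
We recall the argument in a form that we will use again in the appendix.

\begin{rec}\label{rec:adams}
Evenly graded $\MU_*\MU$-comodules are quasi-coherent sheaves on the moduli stack of formal groups over $\Z_{(p)}$-algebras.
Put $\ell=1+2p$.
Every such formal group has a natural automorphism $[\ell]$, which acts on its Lie algebra by $\ell$.
This gives an automorphism $\varphi$ of the identity functor on evenly graded comodules which acts on $\Sigma^{2b}\MU_*$ by $\ell^b$.
By naturality with respect to Yoneda extensions, $\varphi_C$ acts on
\[ \Ext^{s,2u}(\MU_*,C)=\Ext^s(\Sigma^{2u}\MU_*,C) \]
as multiplication by $\ell^u$.
Taking $C=\MU_*$, we find that $\ell^u-1$ annihilates $E_2^{s,2u}(\Ss)$.
Note that $v_p(\ell^u-1)\le2+v_p(u)$ for $u\neq0$. \tqed
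\end{rec}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $E_2^{s,t}(\Ss)$ vanishes if $t$ is odd, and also if $s=0$ and $t>0$.
Hence $\pi_n\Ss/F_\MU^{m+1}$ is zero if $m=0$, and in general its exponent is at most
\[ \sum_{n<2u\le n+m}(2+v_p(u)). \]
The sum runs over at most $(m+1)/2$ consecutive positive integers.
Each is less than $p^{m+2}$, so has valuation at most $m+1$.
For $m\ge1$, Lemma \ref{lem:count} below bounds the sum by
\[ \tfrac32(m+1)-1+(m+1)\le4m. \]
Adding the exponent $e$ of Theorem \ref{thm:high} gives at most $\binom{m+3}{3}+3m$.
\end{proof}

The leading term is the same for any finite spectrum.

\begin{cor}
If $X$ is a finite spectrum, then $\tors_p(\pi_nX)\le\frac16\log_p(n)^3+O_X(\log(n)^2)$.
\end{cor}

\begin{proof}
After a shift we may assume that $X$ is connective.
By Landweber's filtration theorem \cite{Lan}, $\BP_*X$ has a finite filtration by comodules whose quotients are shifts of $\BP_*/(p,v_1,\dots,v_{h-1})$, with $h\ge0$.
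If $h>0$ the corresponding Ext groups are killed by $p$, and if $h=0$ they are shifts of $E_2(\Ss)$.
For $n$ large, Recollection \ref{rec:adams} and Lemma \ref{lem:count} therefore show that the filtrations $0\le s\le m(n)$ contribute $O_X(\log(n))$.
Theorem \ref{thm:high} handles the rest.
\end{proof}

\begin{lem}\label{lem:count}
If $I$ is a set of $c\ge1$ consecutive positive integers, then
\[ \sum_{u\in I}(2+v_p(u))\le3c-1+\max_{u\in I}v_p(u). \]
\end{lem}

\begin{proof}
Choose $u_0\in I$ of maximal valuation.
For $u\ne u_0$ we have $v_p(u)\le v_p(u-u_0)$.
The valuations of these elements thus add up to at most $v_p(a!\,b!)\le a+b$, where $a$ and $b$ count the elements on either side of $u_0$ and $a+b=c-1$.
\end{proof}

\section{A transfer for $X(k)\to X(k+1)$}\label{sec:transfer}

In this section we prove Proposition \ref{prop:key}.
Fix $k$, $N=p^j$, $R=X(k)$ and $E=X(k+1)$, and abbreviate $J_E$ to $J$.
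We will factor multiplication by $N$ on $R$ through a spectrum which, in a range, has a resolution by two $E$-modules.

\begin{prop}\label{prop:Z}
There is a cofiber sequence of spectra $Z\to Y\to Q$ with the following properties.
\begin{enumerate}
\item There are maps $R\to Z\to R$ whose composite is multiplication by $N$.
\item $Y$ is an $E$-module.
\item The connecting map $\Sigma^{-1}Q\to Z$ is null after tensoring with $E$.
\item There is a map $\theta\colon Q\to\Sigma^{2kN}Y$ whose cofiber is $2k((p-1)N+1)$-connective.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:key}, given Proposition \ref{prop:Z}]
We begin with a version of Schanuel's lemma.
Let $P$ be the pushout of $Y\leftarrow Z\to E\otimes Z$.
It lies in two cofiber sequences
\[ E\otimes Z\to P\to Q\qquad\text{and}\qquad Y\to P\to\Sigma J\otimes Z. \]
The first has connecting map $\Sigma^{-1}Q\to Z\to E\otimes Z$, which is null by (3).
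The second has connecting map $J\otimes Z\to Z\to Y$, which factors through $\varepsilon\otimes Y$ and so is null by (2).
Both sequences split, and therefore
\begin{equation}\label{eq:retract} \Sigma J\otimes Z\ \text{ is a retract of }\ (E\otimes Z)\oplus Q. \end{equation}

Call a spectrum $U$ \emph{good} if $\varepsilon$ induces the zero map $\pi_{n+1}(J\otimes U\otimes M)\to\pi_{n+1}(U\otimes M)$.
Every $E$-module is good, and finite sums and retracts of good spectra are good.
By (4), the inequality \eqref{eq:range} and the connectivity of $M$, the cofiber of $\theta\otimes M$ has trivial $\pi_{n+2}$.
So $\theta\otimes M$ is injective on $\pi_{n+1}$.
Since $\Sigma^{2kN}Y$ is an $E$-module, it follows that $Q$ is good.

By \eqref{eq:retract}, $\Sigma J\otimes Z$ is good.
In other words,
\[ \pi_n(J\otimes J\otimes Z\otimes M)\to\pi_n(J\otimes Z\otimes M) \]
is zero.
By (1), $N$ times the corresponding map for $R$ factors through this one.
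\end{proof}

\subsection{The construction}\

\begin{rec}
Let $H=\Omega S^{2k+1}$, a simply connected group object in spaces.
The James construction gives $H$ one cell in each dimension $2kb$ for $b\ge0$, and a splitting $\Sigma^\infty_+H\simeq\bigoplus_b\Ss^{2kb}$ compatible with skeleta.
Its homology is the Hopf algebra $\Z_{(p)}[t]$ on a primitive class of degree $2k$.

The fiber sequence $\Omega\SU(k)\to\Omega\SU(k+1)\to H$ exhibits $E$ as a Thom spectrum over $R$ \cite[Theorem 1 and Section 3]{Bea}.
That is, taking Thom spectra of the fibers gives a local system $\LL$ of left $R$-modules on $H$, with value $R$ at the identity element and with $\colim_H\LL\simeq E$.
The inclusion of the value at the identity is the map $R\to E$. \tqed
\end{rec}

\begin{cnstr}\label{cnstr:Z}
Let $K\subset H$ be the skeleton with $N$ cells, in dimensions $0,2k,\dots,2k(N-1)$.
Define a local system of left $R$-modules on $K\times H$ by
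\[ W(y,x)=\LL(y^{-1}x). \]
For $y\in K$ put
\[ Z_y=\colim_{x\in K}W(y,x),\qquad Y_y=\colim_{x\in H}W(y,x),\qquad Q_y=\operatorname{cofib}(Z_y\to Y_y). \]
These are local systems on $K$, and we let $Z\to Y\to Q$ be the cofiber sequence of their limits over $K$. \tqed
\end{cnstr}

Since $K$ is a finite complex, limits over $K$ commute with colimits, with tensor products and with base change.
We will use base change along the truncation $R\to\Z_{(p)}$, where $\Z_{(p)}$ stands for its Eilenberg--Mac Lane spectrum.
The space of automorphisms of the module $\Z_{(p)}$ is discrete.
So on a simply connected space, any local system of free rank one $\Z_{(p)}$-modules is constant, and a trivialization is determined by its value at one point.

\subsection{The trace}\

\begin{proof}[Proof of Proposition \ref{prop:Z}(1)]
The map $y\mapsto y^{-1}y$ is null, so the restriction of $W$ to the diagonal of $K\times K$ is constant with value $R$.
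Fix such an identification.
Including the point $x=y$ into the colimit gives a map
\[ \eta\colon R\to\lim_{y\in K}R\simeq\lim_{y\in K}W(y,y)\to\lim_{y\in K}\colim_{x\in K}W(y,x)=Z. \]
Interchanging the limit and colimit, and then projecting from the limit to the point $y=x$, gives a map
\[ \tau\colon Z\simeq\colim_{x\in K}\lim_{y\in K}W(y,x)\to\colim_{x\in K}W(x,x)\simeq\colim_{x\in K}R\to R. \]
Both maps are $R$-linear.
Hence $\tau\eta$ is multiplication by an element of $\pi_0R=\Z_{(p)}$, which we may compute after base change to $\Z_{(p)}$.

After base change $W$ is constant on $K\times K$, compatibly with the chosen identification on the diagonal.
Writing $C$ for the $\Z_{(p)}$-chains on $K$, the composite $\tau\eta$ becomes
\[ \Z_{(p)}\xrightarrow{\ \mathrm{id}_C\ }\operatorname{Hom}(C,C)\simeq C\otimes C^\vee\xrightarrow{\ \mathrm{ev}\ }\Z_{(p)}. \]
This is the trace of the identity of $C$, which is the Euler characteristic of $K$.
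As $K$ has $N$ cells, all of even dimension, it equals $N$.
\end{proof}

\subsection{The resolution}\

\begin{proof}[Proof of Proposition \ref{prop:Z}(2)]
The shear map $(y,x)\mapsto(y,y^{-1}x)$ is a self-equivalence of $K\times H$ over $K$.
It identifies $W$ with the pullback of $\LL$ along the second projection.
So the local system $y\mapsto Y_y$ is constant with value $\colim_H\LL=E$.
Thus $Y\simeq E\otimes D(\Sigma^\infty_+K)$, where $D$ is the Spanier--Whitehead dual, and this is an $E$-module.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Z}(3)]
By Recollection \ref{rec:Xk}(2), the map $E\otimes R\to E\otimes E$ is the inclusion of a summand of a free $E$-module.
Choose a retraction.
Since $E\otimes E\simeq\colim_H(E\otimes\LL)$, the retraction is adjoint to a map of local systems of spectra from $E\otimes\LL$ to the constant system with value $E\otimes R$.
This map is an equivalence at the identity element, and hence everywhere because $H$ is connected.

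It follows that $E\otimes W$ is constant on $K\times H$.
The map $E\otimes Z\to E\otimes Y$ is therefore obtained by tensoring $\Sigma^\infty_+K\to\Sigma^\infty_+H$ with $E\otimes R\otimes D(\Sigma^\infty_+K)$.
By the James splitting it is split injective, which proves (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Z}(4)]
For any map of spaces $A\to H$, the graph $A\to H\times A$ induces a Thom diagonal
\[ \colim_{x\in A}W(y,x)\longrightarrow Y_y\otimes\Sigma^\infty_+A, \]
which is $R$-linear and natural in $y$ and $A$.
Taking cofibers for $K\subset H$ gives a map $Q_y\to Y_y\otimes\Sigma^\infty(H/K)$.
The James splitting provides a map $\Sigma^\infty(H/K)\to\Ss^{2kN}$ of degree one on the bottom cell.
Composing, we obtain $R$-linear maps
\[ \theta_y\colon Q_y\to\Sigma^{2kN}Y_y, \]
natural in $y$.
Let $\theta$ be their limit over $K$.

Fix $y$ and base change to $\Z_{(p)}$.
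The local system $W(y,-)$ becomes constant, and on homotopy groups $\theta_y$ becomes the map $H_*(H,K)\to H_{*-2kN}(H)$ given by a component of the coproduct:
\[ t^b\longmapsto\binom bN t^{b-N}\qquad(b\ge N). \]
This map is injective.
For $N\le b<pN$, Lucas' theorem gives $\binom bN\equiv\lfloor b/N\rfloor\not\equiv0\pmod p$, so the map is an isomorphism in degrees below $2kpN$.
The cofiber of $\theta_y$ is thus a bounded below $R$-module whose base change to $\pi_0R$ is $2kpN$-connective.
By the Hurewicz theorem for $R$-modules, it is itself $2kpN$-connective.

Taking the limit over $K$ lowers connectivity by at most $\dim K=2k(N-1)$.
The cofiber of $\theta$ is therefore $c$-connective for
\[ c=2kpN-2k(N-1)=2k\big((p-1)N+1\big).\qedhere \]
\end{proof}

\appendix

\section{Unstable homotopy groups}\label{app:unstable}

Here we prove Theorem \ref{thm:unstable}.
Only logarithmically many layers of the Goodwillie tower of a sphere contribute to a given stem.
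These layers are not finite spectra, but Theorem \ref{thm:high} still applies to them, so only their low filtrations need attention.

\subsection{Thom spectra over elementary abelian groups}\

\begin{prop}\label{prop:thom}
Let $V$ be a complex representation of $A=(\Z/p)^r$ of complex dimension $d$, let $X=(\Sigma^\infty S^V)_{hA}$, and let
\[ \Delta=\{\dim_\C V^B : B\le A\}. \]
For $q>2d$ and $m=m(q)$, the group $\pi_qX$ is finite and
\[ \tors_p(\pi_qX)\le\binom{m+3}{3}+(r+1)\,|\Delta|\,\Big(\tfrac32m+2+\log_p(q+m+r)\Big). \]
\end{prop}

\begin{proof}
Embed $A$ as the $p$-torsion subgroup of $T=(S^1)^r$.
Write $V$ as a sum of characters and extend each of them to $T$.
Let $L_1,\dots,L_r$ be the $p$-th powers of the coordinate characters, so that $T/A=S(L_1)\times\dots\times S(L_r)$ and
\[ X\simeq\big(\Sigma^\infty(T/A)_+\wedge S^V\big)_{hT}. \]
The cofiber sequences $S(L_i)_+\to S^0\to S^{L_i}$ give $X$ a finite filtration.
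Its graded pieces are $\Sigma^{-a}X_a$ for $0\le a\le r$, where $X_a$ is the sum, over subsets $I\subseteq\{1,\dots,r\}$ of size $a$, of the Thom spectra of $V\oplus\bigoplus_{i\in I}L_i$ over $BT$.

Let $\ell=1+2p$ as before.
The $\ell$-th power map on $T$, together with the map $z\mapsto z^\ell$ on each of the lines above, induces a filtered self-map $\gamma$ of $X$.
We make two observations about it.

First, $\gamma$ acts on $H_{2b}(X_a;\Q)$ by $\ell^b$.
The comodule $\MU_*X_a$ is even and torsion-free, and rationally it is the sum over $b$ of the comodules $\MU_*\otimes H_{2b}(X_a;\Q)$.
So $\gamma$ acts on $\MU_*X_a$ as the automorphism $\varphi$ of Recollection \ref{rec:adams}.

Second, the $\ell$-th power map is the identity on $A$.
So $\gamma$ is induced on homotopy orbits by an $A$-equivariant self-map of $S^V$, which has degree $\ell^{\dim_\C V^B}$ on the $B$-fixed points.
Stably this map is an element of the Burnside ring of $A$, and such elements are determined by their fixed point degrees.
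Hence
\begin{equation}\label{eq:poly} \prod_{\delta\in\Delta}(\gamma-\ell^\delta)=0 \end{equation}
as a self-map of $X$.

The filtration of $X$ induces a $\gamma$-stable filtration of the comodule $\MU_*X$.
Its $a$-th quotient $C_a$ is a subquotient of $\Sigma^{-a}\MU_*X_a$.
By the first observation and Recollection \ref{rec:adams}, the group $\Ext^{s,t}(\MU_*,C_a)$ vanishes if $t+a$ is odd, and otherwise $\gamma$ acts on it by $\ell^{(t+a)/2}$.
Combining this with \eqref{eq:poly} and the long exact sequences in Ext, we see that $E_2^{s,q+s}(X)$ is annihilated by
\[ \prod_{\substack{0\le a\le r\\ q+s+a\text{ even}}}\ \prod_{\delta\in\Delta}\big(\ell^{(q+s+a)/2-\delta}-1\big). \]
The exponents of $\ell$ here are positive, because $q>2d\ge2\delta$.
For fixed $a$ and $\delta$ and for $0\le s\le m$, they run over at most $m/2+1$ consecutive integers, none larger than $q+m+r$.
Lemma \ref{lem:count} now shows that the second term in the statement bounds the exponent of $\pi_qX/F^{m+1}_\MU$.
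Theorem \ref{thm:high} accounts for the first term.
Finiteness follows because $X$ is of finite type.
\end{proof}

\subsection{The proof of Theorem \ref{thm:unstable}}\

\begin{rec}
Let $k\ge2$, and suppose that $k$ is odd or $p=2$.
The Goodwillie tower of the identity at $S^k$ converges, and the connectivity of its layers tends to infinity.
By Arone--Mahowald \cite{AM} and Arone--Dwyer \cite{AD}, its $i$-th layer is trivial unless $i=p^r$, and the $p^r$-th layer is
\[ \Omega^\infty\Sigma^{k-r}L(r)_k. \]
Here $L(r)_k$ is a retract of the Thom spectrum of $k\bar\rho$ over $B(\Z/p)^r$, where $\bar\rho$ is the reduced real regular representation.
See \cite[Section 6.4]{Kuh} for this formulation when $k$ is odd, and \cite{Beh} for all $k$ when $p=2$. \tqed
\end{rec}

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
We may assume $k\ge2$ and $n\ge1$.

Suppose first that $p$ and $k$ are both odd, or that $p=2$ and $k$ is even.
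Then $k\bar\rho$ underlies a complex representation $V$ with $2d=k(p^r-1)$.
The dimension of $V^B$ depends only on the order of $B$, so $|\Delta|\le r+1$.
The $p^r$-th layer contributes to $\pi_{k+n}S^k$ through $\pi_{n+r}L(r)_k$.
This group vanishes unless $n+r\ge k(p^r-1)$, which forces $r\le\log_p(n+1)$.

If $n+r>k(p^r-1)$, then Proposition \ref{prop:thom} shows that the group is finite, with $\tors_p$ at most $O(\log(n)^3)$ independently of $k$.
If $n+r=k(p^r-1)$, then it is a summand of $\Z_{(p)}$.
In this case $n+1+r'>k(p^{r'}-1)$ for all $r'<r$, so $\pi_{k+n+1}$ of each earlier layer is finite.
The boundary map from the previous stage of the tower into this summand is then zero, and the layer contributes no torsion.
Summing over $r$ gives
\begin{equation}\label{eq:good} \tors_p(\pi_{k+n}S^k)=O(\log(n)^4). \end{equation}

If $p$ is odd and $k$ is even, then Serre's splitting $\Omega S^k\simeq S^{k-1}\times\Omega S^{2k-1}$ reduces us to \eqref{eq:good} in stems at most $n$.

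Finally let $p=2$ and let $k\ge3$ be odd.
The EHP sequence contains
\[ \pi_{k+n+2}S^{2k+1}\xrightarrow{\ P\ }\pi_{k+n}S^k\xrightarrow{\ E\ }\pi_{k+n+1}S^{k+1}. \]
The torsion in the group on the right is bounded by \eqref{eq:good}.
The group on the left lies in stem $n+1-k<n$.
If this stem is negative, the group is zero.
If it is zero, the image of $P$ is generated by the Whitehead square of $S^k$, which has order at most $2$.
If it is positive, the group is finite and we repeat the argument for the odd sphere $S^{2k+1}$.
The dimension at least doubles each time, so the process stops after $O(\log(n))$ repetitions, each of which costs $O(\log(n)^4)$.
\end{proof}

\end{document}
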